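\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Partial Linear Statistics with Rough Test Functions]{Partial Linear Eigenvalue Statistics for Wigner Matrices: the Optimal Sobolev Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delete $k$ randomly chosen eigenvalues of a real symmetric Wigner matrix and sum a test function $f$ over the others. We find the limiting fluctuations of this sum, for fixed $k$ and for $\min\{k,n-k\}\to\infty$, for every $f$ in the Sobolev space $\mathcal H_s$ with $s>1/2$. We assume only four moments and a Lindeberg condition. The entries may be discrete, and $f$ may be rough at the spectral edges. The case $k=0$ is the central limit theorem for ordinary linear statistics. We also show that the result is false for $s=1/2$.
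\end{abstract}
\maketitle

\section{Introduction}

\subsection{Wigner Random Matrices}

\begin{definition}[Wigner matrix]
A \emph{Wigner matrix} is a real symmetric matrix $M_n=n^{-1/2}(w_{ij})_{1\le i,j\le n}$ in which the $w_{ij}$, $i\le j$, are independent and centered, with variance $1$ for $i<j$ and variance $\sigma^2\ge0$ for $i=j$. Their laws may depend on $i,j,n$.
\end{definition}

\begin{definition}[Condition {\bf L}]
A sequence of Wigner matrices satisfies condition {\bf L} if $\E w_{ij}^4=m_4$ for all $i<j$ and all $n$, and for each $\eps>0$
$$\frac1{n^2}\sum_{i<j}\E w_{ij}^4\one_{|w_{ij}|>\eps\sqrt n}+\frac1n\sum_i\E w_{ii}^2\one_{|w_{ii}|>\eps\sqrt n}\longrightarrow0.$$
\end{definition}

If the off-diagonal entries share one fixed law and the diagonal entries share another, this asks only for $\E w_{12}^4<\infty$.

Write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $M_n$, and $\mu_1,\dots,\mu_n$ for the same numbers in an independent uniformly random order. Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ be the semicircle density. We study
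$$S_{n,k}[f]:=\sum_{i=1}^{n-k}f(\mu_i),\qquad Y[f]:=\tr f(M_n)-n\int f\rho .$$
Test functions are real and belong to $\mathcal H_s$, with norm $\|f\|_s^2=\int(1+|\xi|)^{2s}|\hat f(\xi)|^2d\xi$. For $s>1/2$ we always take the continuous version of $f$.

\subsection{Known Results}

Put $a_j=\frac1\pi\int_0^\pi f(2\cos\theta)\cos j\theta\,d\theta$ and
\begin{align*}
v^2[f]&:=2\sum_{j\ge1}ja_j^2+(\sigma^2-2)a_1^2+2(m_4-3)a_2^2,\\
e[f]&:=\tfrac14\big(f(2)+f(-2)\big)-\tfrac12a_0+(\sigma^2-2)a_2+(m_4-3)a_4 .
\end{align*}
These are the classical limiting variance and mean of $Y[f]$; see \cite{BY}. The map $u\mapsto u+1/u$ takes the unit disc conformally onto the complement of $[-2,2]$, so the Dirichlet principle gives
\begin{equation}\label{eq:dirichlet}
\sum_j ja_j^2\le C\|f\|_{1/2}^2 .
\end{equation}

\begin{theorem}[Shcherbina \cite{Sh}]\label{thm:sh}
Under condition {\bf L}, if $f\in\mathcal H_s$ with $s>3/2$, then $Y[f]-\E Y[f]\to N(0,v^2[f])$ in distribution.
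\end{theorem}

O'Rourke and Soshnikov \cite{OS} found the limit laws of $S_{n,k}[f]$ for $s>3/2$, under conditions stronger than {\bf L}. For growing $k$ their condition is close to a fifth moment assumption. A non-Hermitian version is in \cite{OW}.

For $k=0$, Johansson \cite{J} conjectured, in the setting of invariant ensembles, that finiteness of the limiting variance is the only requirement. Kopel \cite{Ko} treated the GUE. Sosoe and Wong \cite{SW} reached $s>1$ for Wigner matrices with light tails. The closest earlier result is that of Landon and Sosoe \cite{LS}. They reach $s>1/2$ when $f$ is supported in a compact subset of $(-2,2)$ and the entries have smooth sub-Gaussian densities, and they note that discrete entries seem out of reach of the existing methods. Zhang \cite{Z} studies the same range of $s$ for Gaussian $\beta$-ensembles.

\subsection{Main Results}

Below, $\psi,\psi_1,\psi_2,\dots$ are independent with density $\rho$.

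\begin{theorem}\label{thm:finite}
Assume condition {\bf L}, and let $f\in\mathcal H_s$ with $s>1/2$. For each fixed $k\ge0$,
$$S_{n,k}[f]-(n-k)\int f\rho\longrightarrow Z-\sum_{i=1}^k\big(f(\psi_i)-\E f(\psi_i)\big)$$
in distribution, where $Z\sim N(e[f],v^2[f])$ is independent of the $\psi_i$.
\end{theorem}

\begin{theorem}\label{thm:infty}
Assume condition {\bf L}, and let $f\in\mathcal H_s$ with $s>1/2$. If $\min\{k,n-k\}\to\infty$, then in distribution
$$\sqrt{\frac n{k(n-k)}}\Big(S_{n,k}[f]-(n-k)\int f\rho\Big)\longrightarrow N\big(0,\var f(\psi)\big).$$
\end{theorem}

\begin{remark}\label{rem:center}
If $f$ also has bounded variation on $[-3,3]$, as it does when $s\ge1$, we show that $\E Y[f]\to e[f]$. One may then center by $\E S_{n,k}[f]$, with $Z\sim N(0,v^2[f])$. Thus our theorems contain the Wigner matrix theorems of \cite{OS}.
\end{remark}

The limit in Theorem \ref{thm:finite} involves $m_4$, so four moments are needed. The range of $s$ cannot be enlarged either.

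\begin{theorem}\label{thm:sharp}
Let the $w_{ij}$, $i\le j$, be independent uniform signs. There is a continuous, compactly supported $f\in\mathcal H_{1/2}$ such that $S_{n,k}[f]-c_n$ is not tight for any fixed $k$ and any constants $c_n$.
\end{theorem}

By \eqref{eq:dirichlet}, this $f$ has $v^2[f]<\infty$. So the literal analogue of Johansson's conjecture fails for discrete Wigner matrices. All three theorems come from the following estimate.

\begin{theorem}\label{thm:bound}
Let $K$ be a constant, $s>1/2$, and $\omega_n\to0$. Let $M_n$ be Wigner matrices with $\E w_{ij}^4\le K$ for $i<j$ and $|w_{ij}|\le K\omega_n\sqrt n$ for all $i,j$. Then
$$\sup_n\E Y[f]^2\le C\|f\|_s^2\qquad\text{for all }f\in\mathcal H_s .$$
If the average of $\E w_{ij}^4$ over $i<j$ tends to $m_4$, then also $\E Y[f]\to e[f]$.
\end{theorem}

We do not treat complex entries or the sample covariance matrices of \cite{OS}. We also leave open the endpoint $s=1/2$ for entries with a density.

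\subsection{Notation and Overview}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O_D(n^{-D})$ for every $D$. We write $X\prec X'$ if for every $\eps>0$ we have $|X|\le n^\eps X'$ w.o.p., uniformly in all parameters. Such bounds are only applied to variables with polynomially bounded moments, so they pass to expectations. We write $G(z)=(M-z)^{-1}$ and $m(z)=\int\frac{\rho(x)dx}{x-z}$, so that $1/m=-z-m$. Define $\gamma_j$ by $\int_{-2}^{\gamma_j}\rho=j/n$, and put $\Delta_j=n^{-2/3}\min\{j,n+1-j\}^{-1/3}$.

Section \ref{sec:main} reduces everything to Theorem \ref{thm:bound}. In Section \ref{sec:bound} we split $f$ by frequency, following \cite{SW,LS}. Low frequencies (Section \ref{sec:low}) are handled by the martingale method of \cite{BY,Sh}.

For frequencies up to $n^{1+\delta}$ (Section \ref{sec:mid}) we couple with the GOE by Dyson Brownian motion, as in \cite{BEYY,LSY,LS}. In place of pointwise homogenization \cite{Bo,LX} we use an energy estimate, obtained from Bourgade's observable \cite{Bo}. The Gaussian component is then removed by a comparison that is iterated, in the spirit of \cite{LY}.

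Higher frequencies (Section \ref{sec:high}) are where \cite{LS} needs smooth entries in an essential way. We resample a sparse random set of entries instead, and show that this already smooths the local spectrum. The possible arithmetic obstruction is excluded by a net argument of the kind used in \cite{RV,V}. Two auxiliary results are proved in the appendices.

\section{Proof of Theorems \ref{thm:finite}, \ref{thm:infty} and \ref{thm:sharp}}\label{sec:main}

We use a variant of the truncation in \cite{LY,OS}.

\begin{lemma}\label{lem:trunc}
Let $w$ be centered with $\E w^2\le\tau^2$. Using independent extra randomness, one can construct $\hat w$ with the same mean and variance such that
$$|\hat w|\le2\tau,\quad \Prob(\hat w\ne w)\le\tau^{-2}\E w^2\one_{|w|>\tau},\quad \E|\hat w^4-w^4|\le18\,\E w^4\one_{|w|>\tau}.$$
\end{lemma}
\begin{proof}
Enlarge $\{|w|>\tau\}$ to an event $A$ of probability $\tau^{-2}\E w^2\one_{|w|>\tau}$. The mean $a$ and standard deviation $d$ of $w$ given $A$ satisfy $a^2+d^2\le2\tau^2$. On $A$, replace $w$ by $a\pm d$ with a fair sign.
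\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:finite} and \ref{thm:infty}]
Apply Lemma \ref{lem:trunc} to each entry with $\tau=\omega_n\sqrt n$. If $\omega_n\to0$ slowly enough, condition {\bf L} shows that the expected number of changed entries tends to zero. It also shows that the new matrix $\hat M_n$ satisfies all hypotheses of Theorem \ref{thm:bound}. By Theorem \ref{thm:rigid} below, $\|\hat M_n\|<3$ w.o.p. On that event, if $f$ has bounded variation on $[-3,3]$, interlacing gives
$$|\tr f(M_n)-\tr f(\hat M_n)|\le C_f\operatorname{rank}(M_n-\hat M_n).$$
Hence $\E Y[f]\to e[f]$ for such $f$. This proves Remark \ref{rem:center}, because $\E S_{n,k}[f]=\frac{n-k}n\E\tr f(M_n)$.

Theorem \ref{thm:sh} now gives $Y[f]\to N(e[f],v^2[f])$ for $f\in C_c^\infty$. These functions are dense in $\mathcal H_s$, and $e$ and $v^2$ are continuous there. By Theorem \ref{thm:bound} and $\Prob(M_n\ne\hat M_n)\to0$, the convergence extends to all $f\in\mathcal H_s$.

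Let $k$ be fixed. Given $M_n$, the deleted eigenvalues are within total variation $k^2/n$ of an i.i.d.\ sample from the empirical spectral measure. That measure converges weakly to $\rho$ in probability. So the deleted eigenvalues converge in law to $\psi_1,\dots,\psi_k$ and are asymptotically independent of $Y[f]$. This proves Theorem \ref{thm:finite}.

Let $\min\{k,n-k\}\to\infty$. The numbers $f(\lambda_i)$ are bounded, and their empirical variance tends in probability to $\var f(\psi)$. The central limit theorem for sampling without replacement \cite{ER}, applied conditionally on $M_n$, gives
$$\sqrt{\tfrac n{k(n-k)}}\Big(S_{n,k}[f]-\tfrac{n-k}n\tr f(M_n)\Big)\longrightarrow N(0,\var f(\psi)).$$
Since $Y[f]$ is tight and $n/(k(n-k))\to0$, Theorem \ref{thm:infty} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\mathcal B$ be the Banach space of continuous $f\in\mathcal H_{1/2}$ supported in $[-3,3]$, with norm $\|f\|_\infty+\|f\|_{1/2}$. Put $T_nf=\tr f(M_n)-\tr f(M_n')$, where $M_n'$ is an independent copy. If the theorem fails, the closed sets $\{f:\sup_n\Prob(|T_nf|>j)\le1/10\}$, $j\in\mathbb N$, cover $\mathcal B$. By Baire's theorem there is then a constant $C$ with
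\begin{equation}\label{eq:baire}
\Prob(|T_nf|>C)\le1/5\qquad\text{for all $n$ and all }\|f\|_{\mathcal B}\le3 .
\end{equation}
Choose $h\in C_c^\infty(-3,3)$ with $|h|\le2$ and $h(2\cos\theta)=\cos j\theta$, where $j\ge3$. Then $T_nh\to N(0,j)$. Only finitely many numbers can be eigenvalues of $M_n$. The bump $\min\{1,\log_+(r/|x|)/\log N\}$ has height one, and its $\mathcal H_{1/2}$ norm tends to zero as $N\to\infty$. A combination of disjoint translates of such bumps gives $f_n$ with $\|f_n\|_{\mathcal B}\le3$ that equals $h$ at every possible eigenvalue. Thus $T_nf_n=T_nh$, which contradicts \eqref{eq:baire} for large $j$.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}\label{sec:bound}

We may assume $\omega_n\ge1/\log n$ and that $n$ is large. The comparison argument needs a slightly larger class of matrices. For $K\ge3$, let $\W_K$ consist of the real symmetric random matrices $M$ with independent entries for $a\le b$ such that:
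\begin{itemize}
\item each $M_{ab}$ is the sum of a variable bounded by $K\omega_n$ and an independent centered Gaussian of variance at most $K/n$ (possibly zero);
\item apart from at most $K$ \emph{exceptional} pairs $a\le b$, the entries are centered, $\E M_{aa}^2\le K/n$, and $\E M_{ab}^2=1/n$, $\E M_{ab}^4\le K/n^2$ for $a\ne b$.
\end{itemize}
This class contains the GOE and, for large $K$, the matrices of Theorem \ref{thm:bound}.

\begin{theorem}[Rigidity and delocalization]\label{thm:rigid}
Uniformly over $M\in\W_K$, we have $|\lambda_j-\gamma_j|\prec\Delta_j$, and all coordinates of all unit eigenvectors are $\prec n^{-1/2}$.
\end{theorem}

This is derived from \cite{LY} in Appendix \ref{app:rigid}; related results are in \cite{GNT}. It implies that the number of eigenvalues in any interval $J$ differs from $n\int_J\rho$ by $\prec1$. Hence, for $\eta=\im z>0$,
\begin{equation}\label{eq:local}
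|\tr G(z)-nm(z)|\prec\eta^{-1},\qquad |G_{ab}(z)|\prec1+(n\eta)^{-1}.
\end{equation}

If $\hat h$ is supported in $[-2L,2L]$, define $g$ by $\hat g=e^{|\xi|/L}\hat h$. Then $g$ is the convolution of $h$ with a kernel of $L^1$ norm $O(1)$, and
\begin{equation}\label{eq:poisson}
h(\lambda)=\frac1\pi\im\int\frac{g(x)\,dx}{\lambda-x-i/L}.
\end{equation}
We call such an $h$ \emph{normalized} if $L\|h\|_{L^2}^2\le1$. In that case $\|h\|_\infty+\|g\|_\infty\le C$.

In the next three propositions $M$ is as in Theorem \ref{thm:bound}, $L\ge1$, $\hat h$ is supported in $[-2L,2L]$, and $0<\delta<1/100$ is fixed.

\begin{proposition}\label{prop:low}
For $h\in L^1$,
$$\var Y[h]\le C\|h\|_s^2+CL^Cn^{-1/2}\|h\|_{L^1}^2,\qquad \E Y[h]=e_n[h]+O(L^Cn^{-1/4}\|h\|_{L^1}),$$
where $|e_n[h]|\le C\|h\|_\infty$. If the average fourth moment tends to $m_4$, then $|e_n[h]-e[h]|\le o(1)\|h\|_\infty$.
\end{proposition}

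\begin{proposition}\label{prop:mid}
If $L\le n^{1+\delta}$ and $h$ is normalized, then $\E Y[h]^2\le Cn^{80\delta}$.
\end{proposition}

\begin{proposition}\label{prop:high}
If $L\ge n^{1+\delta}$, $h$ is normalized, and $\hat h$ vanishes on $[-L/2,L/2]$, then $\E Y[h]^2\le Cn^{3\delta}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Since $\|M\|<3$ w.o.p., we may assume that $f$ is supported in $[-4,4]$ and $\|f\|_s\le1$. Let $f_{\le L}$ have Fourier transform $\chi(\xi/L)\hat f(\xi)$, where $\chi$ is smooth, even, supported in $[-2,2]$, and equal to $1$ on $[-1,1]$. Put $f_L=f_{\le L}-f_{\le L/2}$. Take a power of two $L_0\asymp n^c$, with $c>0$ so small that the error terms of Proposition \ref{prop:low} for $f_{\le L_0}$ tend to zero. We have $\sqrt L\|f_L\|_{L^2}\le CL^{1/2-s}$. Summing over powers of two, Propositions \ref{prop:mid} and \ref{prop:high} give
$$\big(\E Y[f-f_{\le L_0}]^2\big)^{1/2}\le Cn^{40\delta}\sum_{L>L_0}L^{1/2-s}.$$
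This tends to zero if $40\delta<c(s-1/2)$. Since $f_{\le L_0}\to f$ uniformly, both claims follow.
\end{proof}

\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

Write $\langle\Phi\rangle=\frac1\pi\im\int g(x)\Phi(x+i/L)dx$, so that $Y[h]=\langle\Xi\rangle$ with $\Xi=\tr G-nm$. Since $m(2\cos\theta+i0)=-e^{-i\theta}$,
\begin{equation}\label{eq:cheb}
\langle\partial_zm^j\rangle=(-1)^jja_j,
\end{equation}
where the $a_j$ are now those of $h$. The symbol $O_*(x)$ denotes a quantity bounded by $CL^Cx$ uniformly for $\im z\ge1/(4L)$. By Cauchy's formula, moment bounds of this kind pass to $z$-derivatives. Note that $1-|m|^2\ge c/L$.

Fix $k$. Let $q$ be column $k$ of $M$ without its diagonal entry, and let $G^{(k)}$ be the resolvent of the corresponding minor. Schur's formula reads $1/G_{kk}=1/m-A-B$, where
$$A=mS_k-M_{kk},\qquad S_k=|q|^2-1,\qquad B=q^T(G^{(k)}-m)q .$$
The three numbers $1/m$, $1/m-A$ and $1/m-A-B$ have imaginary part at most $-\im z$. Hence Taylor expansions between them have $O_*(1)$ coefficients. With $B'=\sum_{a\ne b}q_aq_bG^{(k)}_{ab}$, we claim that
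\begin{equation}\label{eq:AB}
\E|A|^2+\E|A|^4\le C/n,\qquad \E|B|^4=O_*(n^{-2}),\qquad \E|B-B'|^2=O_*(n^{-3/2}).
\end{equation}
The first bound is Rosenthal's inequality, using $\E q_a^8\le C\E q_a^4$. Bounded fourth moments give $\E|B'|^4\le Cn^{-4}\E\|G^{(k)}\|_{\HS}^4=O_*(n^{-2})$. Next,
$$B-B'=\sum_a(q_a^2-\tfrac1n)(G^{(k)}_{aa}-m)+\tfrac1n\big(\tr G^{(k)}-(n-1)m\big).$$
The last term has fourth moment $O_*(n^{-3})$ by \eqref{eq:local}, and the sum has second moment $O_*(1/n)$. It follows that $\E|G_{kk}-m|^2=O_*(1/n)$ for every $k$. As $G-G^{(k)}$ has rank one, $\sum_a\E|G^{(k)}_{aa}-m|^2=O_*(1)$. Rosenthal's inequality now shows that the sum has second and fourth moments $O_*(n^{-2})$. This proves \eqref{eq:AB}.

\subsection{The Variance}
Let $\E_k$ denote conditioning on the upper left $k\times k$ block. We have $\tr G-\tr G^{(k)}=-\partial_z\log(1/m-A-B)$, and by \eqref{eq:AB},
$$\log(1/m-A-B)=\log(1/m)+\log(1-mA)-mB'+R,\qquad \E|R|^2=O_*(n^{-3/2}).$$
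We apply $\E_k-\E_{k-1}$ to each term and sum the second moments over $k$. The term $R$ contributes $O_*(n^{-1/2})\|h\|_{L^1}^2$.

The event $\Omega_k=\{|S_k|+|M_{kk}|\le1/4\}$ holds w.o.p.\ by Bennett's inequality. On it, $\log(1-u^2S_k+uM_{kk})$ is analytic and $O(|S_k|+|M_{kk}|)$ for $|u|\le3/2$. By \eqref{eq:cheb}, $|\langle\partial_z\log(1-mA)\rangle|\le C\|h\|_\infty(|S_k|+|M_{kk}|)$ on $\Omega_k$. These terms contribute $O(\|h\|_\infty^2)$ in total, up to an admissible error.

The $k$th term coming from $B'$ has second moment at most
\begin{equation}\label{eq:mart}
\frac2{n^2}\sum_{a,b<k}\E\Big(\E_{k-1}\langle\partial_z(mG^{(k)}_{ab})\rangle\Big)^2 .
\end{equation}
Let $\tilde M$ be a conditionally independent copy of $M$ given the upper left $(k-1)\times(k-1)$ block, and let $P$ project onto the first $k-1$ coordinates. For $z,w$ in either half-plane, put $T=\frac1n\E\tr PG(z)P\tilde G(w)$. Removing a row and column changes $T$ by $O_*(1/n)$. For $a<k$, with $q,\tilde q$ now the $a$th columns,
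$$\sum_{b<k}G_{ab}\tilde G_{ab}=G_{aa}\tilde G_{aa}\big(1+q^TG^{(a)}P\tilde G^{(a)}\tilde q\big),\qquad\E q\tilde q^T=P/n .$$
Hence $T=\tau m(z)m(w)(1+T)+O_*(n^{-1/2})$ with $\tau=(k-1)/n$, that is,
$$T=\sum_{j\ge1}\tau^jm(z)^jm(w)^j+O_*(n^{-1/2}).$$
By \eqref{eq:cheb}, the quantity \eqref{eq:mart} equals $\frac2n\sum_{j\ge1}\tau^j(j+1)^2a_{j+1}^2+O_*(n^{-3/2})\|h\|_{L^1}^2$. The main terms sum over $k$ to at most $2\sum ja_j^2$, and \eqref{eq:dirichlet} completes the variance bound.

\subsection{The Mean}
Expand $G_{kk}$ to second order in $B$. We have $\E AB'=0$. By \eqref{eq:AB} and H\"older's inequality, the expectations of $|A|^2|B|$, $|A||B|^2$, $|B|^3$ and $(|A|+|B|)|B-B'|$ are $O_*(n^{-5/4})$. Therefore
$$\E G_{kk}=m+m^2\E A+m^3\E\frac{A^2}{1-mA}+m^2\E B+m^3\E B'^2+O_*(n^{-5/4}).$$
Here $\E A=-m/n$. Up to errors $O_*(n^{-3/2})$, we have $\E B'^2=\frac2n(m'-m^2)$ and $\E B=\frac1n(\E\Xi+m-m'/m)$. Sum over $k$ and use $m'=m^2/(1-m^2)$ to get
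$$\E\Xi=m'\Big(\frac m{1-m^2}-2m-2m^3+m\Theta_n(m)\Big)+O_*(n^{-1/4}),$$
where
$$\Theta_n(u)=\sum_k\E\frac{(uS_k-M_{kk})^2\one_{\Omega_k}}{1-u^2S_k+uM_{kk}} .$$
The functions $\Theta_n$ are uniformly bounded on $|u|\le3/2$. Also $\sum_k\E(|S_k|+|M_{kk}|)^3\to0$, because $\omega_n\to0$. So if the average fourth moment tends to $m_4$, then $\Theta_n(u)\to\sigma^2+(m_4-1)u^2$ uniformly on this disc. The claims follow from \eqref{eq:cheb} and the identity $\sum_{j\ge1}a_{2j}=\frac14(h(2)+h(-2))-\frac12a_0$. \qed

\section{Proof of Proposition \ref{prop:mid}}\label{sec:mid}

\subsection{The Gaussian Case}

Let $y_1<\dots<y_n$ be the GOE eigenvalues, with joint density proportional to $\prod_{i<j}|y_i-y_j|\,e^{-n\sum y_i^2/4}$. Let $\rho_n$ be their one-point density, of total mass $n$. The next lemma is proved in Appendix \ref{app:goe}.

\begin{lemma}\label{lem:goe}
We have $\|\rho_n-n\rho\|_{L^1}\prec1$. For bounded measurable $\phi$,
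$$\log\E\exp\sum_i\phi(y_i)\le\int(e^\phi-1)\rho_n .$$
\end{lemma}

Expanding to second order, and using Chernoff's bound, we obtain
\begin{equation}\label{eq:bern}
\var\sum_i\phi(y_i)\le\int\phi^2\rho_n,\qquad\Big|\sum_i\phi(y_i)-\int\phi\rho_n\Big|\prec\Big(\int\phi^2\rho_n\Big)^{1/2}+\|\phi\|_\infty .
\end{equation}

Bisect $\{1,\dots,n\}$ repeatedly, as evenly as possible, down to singletons. For a block $I$ of the resulting tree, let $I^*$ be its parent and let $u_I$ be the average of $u\in\R^n$ over $I$. For the root, set $u_{I^*}=0$. For the other blocks,
\begin{equation}\label{eq:haar}
(u_I-u_{I^*})^2\le C|I|^{-2}\sum_{i,j\in I^*}(u_i-u_j)^2 .
\end{equation}
Put $J_I=[\gamma_{\min I-1},\gamma_{\max I}]$ and $N_I=|I|/|J_I|$. Since $\gamma_i-\gamma_{i-1}\asymp\Delta_i$, we have
$$|J_{I^*}|\le C|J_I|,\qquad cn^{2/3}\le N_I\le Cn,\qquad n\sup_{J_I}\rho\le CN_I .$$
In particular, every point of $J_I$ is within $C(N_I/n)^2$ of $\{\pm2\}$. Fix a small $\eps>0$, and let $J_I^+$ be $J_I$ dilated by $n^\eps$ about its center. Within one generation, the length of $J_I$ is proportional to the $(-1/3)$ power of its rank from the nearer edge. Hence each point lies in at most $n^{C\eps}$ of the intervals $J_I^+$.

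For a $C^2$ function $h$, define
$$Z_I(a)=\sum_{i\in I}h'(y_i+a),\qquad Q(J)=\int_J\big(Lh^2+L^{-1}h'^2+L^{-3}h''^2\big).$$

\begin{lemma}\label{lem:block}
For deterministic $|a|\le n^{\eps/2}|J_I|$, we have $|Z_I(a)|\prec(N_I+L)\,Q(J_I^+)^{1/2}$.
\end{lemma}
\begin{proof}
Write $Q=Q(J_I^+)$. Treating $|J_I^+|\le1/L$ and $|J_I^+|>1/L$ separately, we see that the oscillation of $h$ on $J_I^+$ is $O(\sqrt Q)$. Since $|J_I^+|\ge1/N_I$, we also have $\sup_{J_I^+}h'^2\le(N_IL+L^2)Q$. By rigidity, replacing the condition $i\in I$ by $y_i\in J_I$ changes $\prec1$ terms of $Z_I(a)$, each with $y_i+a\in J_I^+$. Lemma \ref{lem:goe} and \eqref{eq:bern} then give
$$|Z_I(a)|\prec n\Big|\int_{J_I}h'(x+a)\rho(x)dx\Big|+\Big(N_I\int_{J_I^+}h'^2\Big)^{1/2}+\sup_{J_I^+}|h'| .$$
Integration by parts bounds the first term by $CN_I\sqrt Q$.
\end{proof}

From now on $h$ is as in Proposition \ref{prop:mid}, so $Q(\R)\le C$.

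\begin{lemma}\label{lem:goevar}
For the GOE, $\E Y[h]^2\prec1$.
\end{lemma}
\begin{proof}
The mean is $\prec1$ by Lemma \ref{lem:goe}. If $L\le n^{2/3}$, put $\tilde h=h$. Otherwise let $\kappa=(L/n)^2\ge1/L$ and $\tilde h=\chi h$. Here $\chi$ is a smooth cutoff on scale $\kappa$, equal to $1$ for $|x|\le2-2\kappa$ and to $0$ for $|x|\ge2-\kappa$; if $\kappa>1/2$, take $\chi=0$. By \eqref{eq:bern},
$$\var Y[h-\tilde h]\prec n\sqrt\kappa\,\|h\|_{L^2}^2+\|h\|_\infty^2\le C .$$
For $\tilde h$ we still have $Q(\R)\le C$. Moreover $L\le Cn^\eps N_I$ whenever $J_I^+$ meets the support of $\tilde h$.

The Brascamp--Lieb inequality \cite{BL} gives
$$\var Y[\tilde h]\le\E\sup_u\frac{(\sum_i\tilde h'(y_i)u_i)^2}{\mathcal E(u)},\qquad\mathcal E(u)=\frac n2|u|^2+\sum_{i<j}\frac{(u_i-u_j)^2}{(y_i-y_j)^2}.$$
By \eqref{eq:haar} and rigidity, $\sum_IN_I^2(u_I-u_{I^*})^2\prec\mathcal E(u)$ for all $u$ at once. With $Z_I$ formed from $\tilde h$, we have $\sum_i\tilde h'(y_i)u_i=\sum_I(u_I-u_{I^*})Z_I(0)$. By Cauchy--Schwarz and Lemma \ref{lem:block}, the supremum is $\prec\sum_IN_I^{-2}Z_I(0)^2\prec n^{C\eps}$. As $\eps$ is arbitrary, the lemma follows.
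\end{proof}

\subsection{Coupling}

For $M\in\W_K$, let $M_t=e^{-t/2}M+\sqrt{1-e^{-t}}\,H$, where $H$ is an independent GOE matrix. Then $M_t\in\W_K$. Put $t_0=n^{-19\delta}$.

\begin{lemma}\label{lem:couple}
Uniformly over $M\in\W_K$, we have $t_0^{-1}\int_{t_0}^{2t_0}\E Y[h](M_t)^2dt\le Cn^{80\delta}$.
\end{lemma}
\begin{proof}
Let $\lambda(0)$ be the spectrum of $M$, and let $y(0)$ be an independent GOE spectrum. For $0\le\theta\le1$, let $x=x^\theta$ solve
$$dx_i=\sqrt{2/n}\,dB_i+\Big(\frac1n\sum_{j\ne i}\frac1{x_i-x_j}-\frac{x_i}2\Big)dt,\qquad x^\theta(0)=\theta\lambda(0)+(1-\theta)y(0),$$
with the same Brownian motions for all $\theta$. Then $\lambda(t):=x^1(t)$ has the law of the spectrum of $M_t$, and $y(t):=x^0(t)$ is a GOE spectrum. As in \cite{LSY,Bo}, $\lambda-y=\int_0^1u\,d\theta$, where $u=\partial_\theta x^\theta$ solves
$$\dot u_i=\frac1n\sum_{j\ne i}\frac{u_j-u_i}{(x_i-x_j)^2}-\frac{u_i}2 .$$
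This equation does not increase $\max|u_i|$, and $|u(0)|^2\prec\sum\Delta_j^2\le C/n$.

\emph{Step 1: $|x_j(t)-\gamma_j|\prec\Delta_j$ for each $t$ and $\theta$.} This holds at $t=0$. The vector $x(t)$ is distributed as the spectrum of $e^{-t/2}X+\sqrt{1-e^{-t}}H$, for any symmetric $X$ with spectrum $x(0)$ that is independent of $H$. Let $H_0$ be a further GOE matrix, and let $r=\lceil n^\eps\rceil$. W.o.p., $x_j(0)\le\lambda_{j+r}(H_0)$ for all $j\le n-r$. So $X$ can be chosen to commute with $H_0$, with $X-H_0$ having at most $r$ positive eigenvalues. Weyl's inequality and rigidity of the GOE give $x_j(t)\le\gamma_j+n^{C\eps}\Delta_j$ for $j\le n-r$. For $j>n-r$, choose $X$ with $\|X-H_0\|\prec n^{-2/3}$ instead. The lower bounds are symmetric.

\emph{Step 2: an energy estimate.} Put
$$v_i=e^tu_i^2,\qquad\Gamma_i=\frac{e^t}n\sum_{j\ne i}\frac{(u_i-u_j)^2}{(x_i-x_j)^2},\qquad r_i=\frac1{x_i-z},\qquad F_t(z)=\sum_iv_ir_i .$$
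Then $\dot v_i=\frac1n\sum_{j\ne i}(v_j-v_i)/(x_i-x_j)^2-\Gamma_i$. By It\^o's formula, $F_t(z)$ has drift
\begin{equation}\label{eq:drift}
\Big(\frac1n\sum_jr_j+\frac z2\Big)\partial_zF+\frac F2+\frac1n\sum_iv_ir_i^3-\sum_i\Gamma_ir_i .
\end{equation}
Fix $T\in[t_0,2t_0]$ and $\vartheta\in[n^{-1/3+\eps},1]$. For $t\le T$ let
$$z_t=-2\cos(\vartheta+ia_t),\qquad a_t=\vartheta+(T-t)/2 .$$
Then $\dot z_t=-m(z_t)-z_t/2$ and $\eta_t:=\im z_t\asymp\vartheta a_t$. Step 1 gives $|\frac1n\sum r_j-m|\prec1/(n\eta_t)$, and we have $\sum v_i|r_i|^2=\im F/\eta_t$. Hence \eqref{eq:drift} yields, for any $D$,
$$\frac d{dt}\E\im F_t(z_t)\le\Big(\frac12+\frac{n^\eps}{n\eta_t^2}\Big)\E\im F_t(z_t)-\E\sum_i\Gamma_i\im r_i+O(n^{-D}).$$
The bracket has bounded integral over $[0,T]$, because $n\vartheta^3\ge n^{3\eps}$. The point $z_0$ is at distance at least $ca_0^2\ge c't_0^2$ from $[-2,2]$, so $\E\im F_0(z_0)\prec\vartheta t_0^{-3}/n$. By Gronwall's inequality,
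$$\E\int_0^T\sum_i\Gamma_i\im r_i\,dt\prec\vartheta t_0^{-3}/n .$$
If $T-t\le\min\{\vartheta,t_0\}$ and $i\le n\vartheta^3$, then w.o.p.\ $|x_i+2|\le C\vartheta^2$ and so $\im r_i\ge c\vartheta^{-2}$. Covering $[t_0,2t_0]$ by such time intervals gives
$$\frac1{t_0}\int_{t_0}^{2t_0}\E\sum_{i\le n\vartheta^3}\Gamma_i\,dt\prec\vartheta^2t_0^{-4}/n .$$
For $i\le(n+1)/2$, take the least admissible $\vartheta\in2^{\mathbb Z}$ with $i\le n\vartheta^3$. Step 1 gives $|x_i-x_j|\prec|i-j|\Delta_i\le Cn^\eps|i-j|/(n\vartheta)$ for all $j\ne i$. The remaining $i$ are treated by symmetry. Summing over $\vartheta$, and recalling that $\eps$ is arbitrary,
$$\frac1{t_0}\int_{t_0}^{2t_0}\E\sum_{i\ne j}\frac{(u_i-u_j)^2}{(i-j)^2}\,dt\prec n^{-2}t_0^{-4}.$$
The average of the $u_i(t)$ is $e^{-t/2}$ times its initial value, so it is $\prec1/n$. By \eqref{eq:haar} and Jensen's inequality in $\theta$, the vector $d=\lambda(t)-y(t)$ satisfies
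\begin{equation}\label{eq:energy}
\frac1{t_0}\int_{t_0}^{2t_0}\E\sum_I(d_I-d_{I^*})^2dt\prec n^{-2}t_0^{-4}.
\end{equation}

\emph{Step 3: chaining.} Telescoping along the tree,
$$\sum_ih(\lambda_i(t))-\sum_ih(y_i(t))=\sum_I\int_{d_{I^*}}^{d_I}Z_I(a)\,da .$$
By rigidity, $|d_I|+|d_{I^*}|\prec|J_I|$. Since $\|h''\|_\infty\le CL^2$, Lemma \ref{lem:block} and a polynomially fine net in $a$ give $\sum_I\sup_aZ_I(a)^2\prec n^{C\eps}(n+L)^2$, where $a$ ranges over $|a|\le n^{\eps/2}|J_I|$. Cauchy--Schwarz, \eqref{eq:energy} and Lemma \ref{lem:goevar} now bound the quantity in the lemma by $n^{C\eps+2\delta}t_0^{-4}=n^{C\eps+78\delta}$.
\end{proof}

\subsection{Comparison}

Let $\Lambda_K=1+\sup_{M\in\W_K}\E Y[h]^2$, so that $\Lambda_K\le Cn^2$. Given $M\in\W_K$, let $\phi_{ab}(\zeta)$ be the value of $\E Y[h]^2$ after the entries $(a,b)$ and $(b,a)$ are set equal to $\zeta$. For $|\zeta|\le3K\omega_n$ the modified matrix is in $\W_{3K}$, so $0\le\phi_{ab}\le\Lambda_{3K}$.

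The $j$th $\zeta$-derivative of $\tr G$ is a sum of $O_j(1)$ products of $j-1$ entries of $G$ and one entry of $G^2$. At $z=x+i/L$ we have $|G_{cd}|\prec n^\delta$ by \eqref{eq:local}, and $\int|(G^2)_{cd}|dx\le\pi L$. So \eqref{eq:poisson} gives $|\phi_{ab}^{(j)}|\le C_jn^{5+2\delta j}$ for $|\zeta|\le3K\omega_n$. For all other $\zeta$ the derivatives are still polynomially bounded. Thus the Gaussian tails of the entries are negligible in what follows.

On an interval of length $\ell$, any smooth $\phi$ satisfies
\begin{equation}\label{eq:interp}
\|\phi^{(j)}\|_\infty\le C_N\big(\ell^{-j}\|\phi\|_\infty+\ell^{N-j}\|\phi^{(N)}\|_\infty\big),\qquad j\le N .
\end{equation}
Taking $\ell=n^{-3\delta}$ and $N$ large, we get
\begin{equation}\label{eq:deriv}
|\phi_{ab}^{(j)}(\zeta)|\le Cn^{3\delta j}\Lambda_{3K}\qquad(j\le4,\ |\zeta|\le2K\omega_n).
\end{equation}

The third derivative needs a further gain. Suppose that $a\ne b$ and that row $a$ has no exceptional entry. Conjugation by the sign change of coordinate $a$ preserves the spectrum. Hence $\phi_{ab}(-\zeta)$ is the value of $\phi_{ab}(\zeta)$ for the matrix in which the entries $M_{ac}$, $c\ne a,b$, are negated. Restore these signs one at a time. Each step preserves two moments, so by \eqref{eq:deriv} for $\W_{3K}$ it costs $O(n^{-3/2+9\delta}\Lambda_{9K})$. Thus
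$$|\phi_{ab}(\zeta)-\phi_{ab}(-\zeta)|\le Cn^{-1/2+9\delta}\Lambda_{9K}\qquad(|\zeta|\le K\omega_n).$$
Applying \eqref{eq:interp} to this difference gives
\begin{equation}\label{eq:third}
|\phi_{ab}'''(0)|\le Cn^{-1/2+18\delta}\Lambda_{9K}.
\end{equation}

Now form $\phi_{ab}$ from $M_t$, and write $\zeta_{ab}=(M_t)_{ab}$. Then
$$\frac d{dt}\E Y[h](M_t)^2=\sum_{a\le b}\E\Big[\frac{1+\one_{a=b}}{2n}\phi_{ab}''(\zeta_{ab})-\frac12\zeta_{ab}\phi_{ab}'(\zeta_{ab})\Big].$$
By \eqref{eq:deriv}, the diagonal and exceptional pairs contribute $O(n^{6\delta}\Lambda_{3K})$ in total. Each other pair contributes $-\frac14\phi_{ab}'''(0)\E\zeta_{ab}^3+O(n^{-2+12\delta}\Lambda_{3K})$, by Taylor's formula. We use \eqref{eq:deriv} for the $O(n)$ pairs whose row has an exceptional entry, and \eqref{eq:third} for the rest. The time derivative is therefore $O(n^{18\delta}\Lambda_{9K})$. Together with Lemma \ref{lem:couple}, this gives
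$$\Lambda_K\le C_Kn^{80\delta}+C_Kn^{-\delta}\Lambda_{9K}.$$
Iterating $\lceil2/\delta\rceil$ times proves Proposition \ref{prop:mid}. \qed

\section{Proof of Proposition \ref{prop:high}}\label{sec:high}

Since $\hat\rho(\xi)=O(|\xi|^{-3/2})$, we have $n|\int h\rho|\le C$. It remains to bound $\E(\tr h(M))^2$. Until the last paragraph of this section, assume $n^{1+\delta}\le L\le n^{2-\delta}$. For $E\in n^{-1}\mathbb Z$, let $J_E=[E-2/n,E+2/n]$, and let $\mathcal V_E$ be the spectral subspace of $M$ for $J_E$. By Theorem \ref{thm:rigid}, $\dim\mathcal V_E\prec1$, and the unit vectors of $\mathcal V_E$ have coordinates $\prec n^{-1/2}$.

\subsection{Absence of Arithmetic Structure}

Put $\alpha=\delta/100$ and $\kappa=n^{-\delta/10}$. Call a pair $a\ne b$ \emph{active} if $|w_{ab}|\le K_0$, where $K_0$ is a large constant. Then w.o.p.\ each column has at most $\alpha n/2$ inactive pairs. Let $\varphi_{ab}$ be the characteristic function of $w_{ab}$ conditioned on $|w_{ab}|\le K_0$, and let $\Psi_{ab}=(1-|\varphi_{ab}|^2)^{1/2}$. If $w,w'$ are independent with this conditional law, then $2\Psi_{ab}(u)^2=\E|1-e^{iu(w-w')}|^2$. So $\Psi_{ab}$ is even, subadditive and Lipschitz. The fourth moment bound gives $\Psi_{ab}(u)\ge c|u|$ for $|u|\le c$.

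\begin{lemma}\label{lem:arith}
The following holds w.o.p. For all $b$, all disjoint $J_E,J_{E'}$, and all $v\in\mathcal V_E\oplus\mathcal V_{E'}$ with $n^{-2}\le|v|\le n^{1-\delta/2}$, at least $\alpha n$ indices $a\ne b$ satisfy
$$\Psi_{ab}(v_a)\ge\kappa\min\{1,|v|/\sqrt n\}.$$
\end{lemma}
\begin{proof}
Fix $\eps>0$ much smaller than $\delta$. We work on the event of Theorem \ref{thm:rigid}, and suppose that the conclusion fails for $v$. The vector $v$ lies in a plane spanned by two orthogonal vectors, each from a single space $\mathcal V_E$. (If one component of $v$ vanishes, use an eigenvector orthogonal to $v$.) So there are an $n\times2$ matrix $X$ with first column $x=\sqrt n\,v/|v|$ and a $2\times2$ matrix $\Theta$ such that
$$X^TX=nI,\qquad\max|X_{aj}|\le n^\eps,\qquad\|\Theta\|\le4,\qquad\|MX-X\Theta\|_{\HS}\le Cn^{-1/2}.$$
Round $|v|/\sqrt n$ and the entries of $\Theta$ to $n^{-10}\mathbb Z$, obtaining $t$ and $\hat\Theta$. There are $n^{O(1)}$ choices of $b,t,\hat\Theta$. Put $r=\kappa/\max\{1,t\}$, so that $r\ge cn^{-1/2+2\delta/5}$. Round the entries of $X$ to $r\mathbb Z$, obtaining $\hat X$. Then
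\begin{equation}\label{eq:approx}
\|M\hat X-\hat X\hat\Theta\|_{\HS}\le Cr\sqrt n .
\end{equation}

We first count the possible $\hat X$. Each entry has at most $Cn^\eps/r$ values. For all but $\alpha n+1$ indices $a$ we have $\Psi_{ab}(tx_a)\le2\kappa\min\{1,t\}$. By subadditivity, two points of this sublevel set of $\Psi_{ab}$ that are within distance $c$ are in fact within $C\kappa\min\{1,t\}$. So $x_a$ lies in one of $Cn^\eps\max\{1,t\}=Cn^\eps\kappa/r$ prescribed intervals of length $Cr$. The number of possible $\hat X$ is thus at most $n^C(Cn^\eps/r)^{2n}\kappa^{(1-\alpha)n}$.

Now fix one of them, with rows $\hat X_j\in\R^2$. The entries are at most $2n^\eps$, and $\hat X^T\hat X=n(I+o(1))$. A random choice therefore shows that some set $\mathcal I$ with $|\mathcal I|\le\alpha n$ satisfies $\sum_{j\in\mathcal I}(\omega\cdot\hat X_j)^2\ge c\alpha n|\omega|^2$ for all $\omega\in\R^2$. Condition on all entries of $M$ except the $M_{aj}$ with $a\notin\mathcal I$, $j\in\mathcal I$. The rows $\xi_a$, $a\notin\mathcal I$, of $M\hat X-\hat X\hat\Theta$ are then independent. They satisfy $|\E e^{i\omega\cdot\xi_a}|\le e^{-c|\omega|^2}$ for $|\omega|\le cn^{1/2-\eps}$. Fourier inversion gives $\E e^{-|\xi_a|^2/r^2}\le Cr^2$. By Markov's inequality, \eqref{eq:approx} has probability at most $(Cr^2)^{(1-\alpha)n}$.

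The union bound is $n^C(Cn^{2\eps}r^{-2\alpha}\kappa^{1-\alpha})^n$. Since $r^{-2\alpha}\le n^{\delta/100}$, this is at most $e^{-n}$.
\end{proof}

\subsection{Decorrelation}

Take a smooth partition of unity $\chi_E(x)=\chi(n(x-E))$, with $\chi\ge0$ supported in $[-1,1]$. With $g$ as in \eqref{eq:poisson}, put
$$Y_E=\frac1\pi\im\int g(x)\chi_E(x)\tr G(x+i/L)\,dx .$$

\begin{lemma}\label{lem:decor}
Let $|E|,|E'|\le5$ and $|E-E'|\ge5/n$. Then $\E Y_E$ and $\E Y_EY_{E'}$ are $O(n^{-D})$ for every $D$.
\end{lemma}
\begin{proof}
We treat the product. The proof for $\E Y_E$ is the same with one factor omitted.

\emph{Step 1: resampling.} Let $p=n^{-\delta/2}/L$. Independently for each active pair, with probability $p$, replace $w_{ab}$ by a fresh sample from its law conditioned on $|w_{ab}|\le K_0$. The resulting matrix $M+B$ has the same law as $M$. Given $M$, the $B_{ab}$, $a<b$, are independent, with $|B_{ab}|\le Cn^{-1/2}$ and $\E B_{ab}^2\le Cp/n$. Moreover, $-p^{-1}\E[B\mid M]$ has independent centered entries of size $O(n^{-1/2})$, so its norm is $\prec1$.

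Let $W=(|M-E|+1/n)^{-1/2}$. Then $\|W\|^2\le n$, and $(W^2)_{aa}\prec1$ by Theorem \ref{thm:rigid}. Write $WBW=\sum_{a<b}B_{ab}W\Pi_{ab}W$ with $\Pi_{ab}=e_ae_b^T+e_be_a^T$. The summands have norm $\prec n^{-1/2}$. In the order of symmetric matrices,
$$(W\Pi_{ab}W)^2\le\big((W^2)_{aa}+(W^2)_{bb}\big)\,W(e_ae_a^T+e_be_b^T)W .$$
So the matrix variance is $\prec pn$, and the conditional mean has norm $\prec pn$. The matrix Bernstein inequality \cite{T} gives
\begin{equation}\label{eq:WBW}
\|WBW\|\prec\sqrt{pn}+n^{-1/2}+pn\le C\sqrt{pn}.
\end{equation}
From now on we condition on an $M$ for which the above bounds on $M$, Theorem \ref{thm:rigid} and Lemma \ref{lem:arith} hold with a sufficiently small exponent $\eps$. We estimate the conditional expectation of $Y_EY_{E'}$ evaluated at $M+B$.

\emph{Step 2: expansion.} Let the columns of $U$ be orthonormal eigenvectors spanning $\mathcal V_E$, and put
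$$P=UU^T,\qquad H=U^TBU,\qquad B_1=B-PBP .$$
For $x\in\operatorname{supp}\chi_E$ and $z=x+i/L$, the matrix $G_0=(M+PBP-z)^{-1}$ is block diagonal. It equals $R=(U^TMU+H-z)^{-1}$ on $\mathcal V_E$ and $(M-z)^{-1}$ on the complement. Hence $G_0=S\tilde GS$, where $S=\sqrt L\,P+W(1-P)$ and $\|\tilde G\|\le C$. Since $PB_1P=0$ and $\|PW^{-1}\|\le\sqrt{3/n}$, \eqref{eq:WBW} yields
$$\|SB_1S\|\le C\sqrt{L/n}\,\|WBW\|\prec n^{-\delta/4}.$$
So the series $\sum_j(-1)^j\tr(G_0B_1)^jG_0$ for $\tr(M+B-z)^{-1}$ may be cut off after $O_D(1)$ terms, with error $O(n^{-D})$ w.o.p. In the rest of the proof, constants may depend on $D$.

Write out the remaining terms in the eigenbasis of $M$. Up to a negligible error, $Y_E$ becomes a linear combination of at most $n^C$ terms $\mathcal P(B)\Phi(H)$ and their complex conjugates, with bounded coefficients. Here $\mathcal P$ is a monomial of bounded degree in the entries of $B$, and
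$$\Phi(H)=\int g(x)\chi_E(x)a(x)\prod_lR_{i_lj_l}\,dx .$$
The product has boundedly many factors, and $a(x)$ is a product of boundedly many factors $(\lambda_j-z)^{-1}$ with $\lambda_j\notin J_E$.

\emph{Step 3: Fourier support.} The $j$th derivative of $\chi_Ea$ is $O_j(n^{C+j})$, and $L\ge n^{1+\delta}$. So $\chi_Ea$ may be replaced by a function with Fourier support in $[-L/4,L/4]$, with an error smaller than every power of $n$. After this replacement, $\tilde g=g\chi_Ea$ has $L^1$ norm at most $n^C$ and Fourier support in $L/4\le|\xi|\le3L$. In particular $\Phi=0$ if the product is empty, and $\|\Phi\|_\infty\le n^C$ in all cases.

Insert $R=i\int_0^\infty e^{-i\tau(U^TMU+H-z)}d\tau$ and integrate in $x$. This expresses $\Phi$ as an absolutely convergent integral of the functions
$$H\longmapsto\prod_l\big[e^{-i\tau_l(U^TMU+H)}\big]_{i_lj_l},\qquad\tau_l\ge0,\quad\tau:=\sum\tau_l\in[L/4,3L].$$
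For complex symmetric $H$, such a function is entire and bounded by $e^{\tau\|\im H\|_{\HS}}$. It is multiplied by $e^{-i\tau\zeta}$ when $H$ is replaced by $H+\zeta I$. We use the pairing $\tr TH$ on real symmetric matrices. By the Paley--Wiener theorem, $\Phi$ and $\bar\Phi$ have Fourier support in
$$\{T:\ \|T\|_{\HS}\le3L,\ |\tr T|\ge L/4\}.$$

Let $U_1,H_1,\Phi_1$ be the corresponding objects for $E'$. We must estimate $\E\,\mathcal P(B)\Phi(H)\Phi_1(H_1)$. The pair $(H,H_1)$ has $N\le n^{C\eps}$ orthonormal coordinates $\zeta_\nu$, each bounded by $n$. Multiply $\Phi\Phi_1$ by $\prod_\nu\operatorname{sinc}^2(\zeta_\nu/n^{C'})$, with $C'$ so large that the resulting error is negligible. The new function has $L^1$ norm at most $n^{CN}$, and its Fourier support has grown by less than $1/n$ in each coordinate. Fourier inversion bounds the expectation by
\begin{equation}\label{eq:four}
n^{CN}\sup_V\big|\E\,\mathcal P(B)e^{i\tr VB}\big| .
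\end{equation}
The supremum is over $V=UTU^T+U_1T_1U_1^T$ with $n^{-C\eps}L\le\|V\|_{\HS}\le6L$.

\emph{Step 4: the characteristic function.} Let $v^{(b)}=2n^{-1/2}Ve_b\in\mathcal V_E\oplus\mathcal V_{E'}$. The expectation in \eqref{eq:four} factors over pairs. Apart from the boundedly many pairs that occur in $\mathcal P$, an active pair contributes a factor of modulus at most
$$1-p+p|\varphi_{ab}(v^{(b)}_a)|\le\exp\big(-p\Psi_{ab}(v_a^{(b)})^2/2\big).$$
All other factors have modulus at most one. We have $\sum_b|v^{(b)}|^2\ge n^{-C\eps}L^2/n$, and delocalization gives $|v^{(b)}|\le n^{C\eps}L/n\le n^{1-\delta/2}$. So by Lemma \ref{lem:arith},
\begin{align*}
\sum_{a<b\text{ active}}\Psi_{ab}(v^{(b)}_a)^2&\ge c\kappa^2\sum_b\min\{n,|v^{(b)}|^2\}-1\\
&\ge n^{-C\eps}\kappa^2\min\{n^2,L^2/n\}\ \ge\ Ln^{4\delta/5-C\eps}.
\end{align*}
Thus \eqref{eq:four} is at most $C\exp(Cn^{C\eps}\log n-n^{\delta/4})$, where the constant multiplying $\eps$ is absolute. For small $\eps$ this is smaller than every power of $n$.
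\end{proof}

\subsection{Conclusion}

We have $\tr h(M)=\sum_EY_E$. On the event $\|M\|\le3$, the $j$th derivative of $\sum_{|E|>5}\chi_E(x)\im\tr G(x+i/L)$ has $L^2$ norm $O_j(n^{j+1})$. Since $\hat g$ vanishes on $[-L/2,L/2]$, it follows that $\sum_{|E|>5}Y_E=O(n^{-D})$ for every $D$.

By rigidity, $\im\tr G(x+i/L)\prec L$, and its integral over $J_E$ is $\prec1$. Cauchy--Schwarz gives $Y_E^2\prec L\int_{J_E}g^2$, so $\sum_{|E|\le5}Y_E^2\prec1$. With Lemma \ref{lem:decor} we conclude that
\begin{equation}\label{eq:highdone}
\E(\tr h(M))^2\prec1,\qquad\E\tr h(M)=O(n^{-D})\qquad(n^{1+\delta}\le L\le n^{2-\delta}).
\end{equation}

Finally let $L>n^{2-\delta}$. Let $L_1$ and $L_2$ be the powers of two just below $n^{2-\delta}$ and just above $n^{1+\delta}$, respectively. Fix a Schwartz function $\phi_0\ge\one_{[-1,1]}$ with Fourier support in $[-1,1]$, and put $\phi(x)=\phi_0(L_1(x-x_0))$. By \eqref{eq:highdone}, $\E\tr(\phi-\phi_{\le L_2})(M)=O(n^{-D})$. Also
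$$|\phi_{\le L_2}(x)|\le C(L_2/L_1)(1+L_2|x-x_0|)^{-2},$$
so rigidity gives $\E\tr\phi(M)\prec n^{2\delta-1}$. Hence the expected number of eigenvalues in any interval of length $1/L_1$ is $\prec n^{2\delta-1}$. Partition $\R$ into such intervals $J$. Then
$$\E(\tr h(M))^2\le n\,\E\sum_ih(\lambda_i)^2\prec n^{2\delta}\sum_J\sup_Jh^2\le n^{2\delta}\int(L_1h^2+2|hh'|)\le Cn^{2\delta}.$$
This proves Proposition \ref{prop:high}. \qed

\appendix

\section{Proof of Theorem \ref{thm:rigid}}\label{app:rigid}

We use \cite[Theorem 3.6]{LY} in the following form. Suppose that $\tilde M$ is symmetric with independent centered entries, that $\E\tilde M_{aa}^2\le C/n$, and that $\E\tilde M_{ab}^2=1/n$ and $\E\tilde M_{ab}^4\le C/n^2$ for $a\ne b$. If all entries are $O(n^{-\delta})$ for some $\delta>0$, then $|\lambda_j(\tilde M)-\gamma_j|\prec\Delta_j$.

Fix $D$ and a small $\delta>0$. Apply Lemma \ref{lem:trunc} with $\tau=n^{1/2-\delta}$ to the entries of $\sqrt nM$ that are not exceptional, and replace the exceptional ones by independent signs. This gives a matrix $\tilde M$ as above. An off-diagonal entry is changed with probability $O(n^{-2+4\delta})$, and a diagonal entry with probability $O(n^{-1+2\delta})$, unless it is exceptional. So with probability $1-O(n^{-D})$, the matrix $R=M-\tilde M$ has at most $n^{5\delta}$ nonzero entries, at most $O_D(1)$ in each row, each of size $O(\omega_n)$.

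Let $M^\theta=\tilde M+\theta R$ for $0\le\theta\le1$. Then $\|M^\theta\|<3$. We claim that its resolvent satisfies
\begin{equation}\label{eq:weak}
\max_{a,b}|G_{ab}(z)-m(z)\one_{a=b}|=o(1)\qquad(|\operatorname{Re}z|\le3,\ n^{-1+8\delta}\le\eta=\im z\le1).
\end{equation}
Fix $\theta$, $z$ and $T=\{a,b\}$, and let $Q$ be the resolvent of the minor with $T$ removed. By interlacing, $\frac1n\tr Q=m+O(n^{-2\delta})$. Let $\tilde q_a,\tilde q_b$ be the corresponding columns of $\tilde M$, restricted to $T^c$. They are independent of $Q$.

Suppose that $\max|Q_{cd}|\le C_0$, so that $\sum_d|Q_{cd}|^2\le C_0/\eta$. By Bernstein's inequality, the coordinates of $Q\tilde q_a$ and $Q\tilde q_b$ are $\prec n^{-\delta}$, and so are the partial sums $\sum_{d<c}Q_{cd}\tilde q_a(d)$. A second application, in martingale form, gives
$$\big|\tilde q_i^TQ\tilde q_j-\one_{i=j}\tfrac1n\tr Q\big|\prec n^{-\delta}\qquad(i,j\in T).$$
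Adding the sparse columns of $\theta R$ changes these forms by $O_D(\omega_n)$. The entries of $M^\theta$ are $o(1)$, so Schur's formula gives $(G_{TT})^{-1}=m^{-1}I+o(1)$. These estimates hold simultaneously for all $T$, on a polynomially fine net in $(\theta,z)$.

The assumption on $Q$ is automatic for $\eta=1$. It also holds whenever the left side of \eqref{eq:weak} is below a small constant, because $|m|\ge c$ and $Q_{cd}=G_{cd}-G_{cT}(G_{TT})^{-1}G_{Td}$. Decreasing $\eta$ along the net proves \eqref{eq:weak}.

By \eqref{eq:weak}, the unit eigenvectors $u_j$ of $M^\theta$ satisfy $u_j(a)^2\le\eta\im G_{aa}(\lambda_j+i\eta)\le2n^{-1+8\delta}$ for the smallest allowed $\eta$. For almost every $\theta$ we therefore have $|\partial_\theta\lambda_j|=|u_j^TRu_j|\le n^{-1+14\delta}$. Since $\Delta_j\ge1/n$ and $\delta,D$ are arbitrary, the theorem follows. \qed

\section{Proof of Lemma \ref{lem:goe}}\label{app:goe}

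\subsection{The Exponential Bound}
This is the log-concavity familiar from Lorentzian polynomials \cite{BH,ALOV}; see \cite{Z} for their use with $\beta$-ensembles. We give a direct proof by Oppenheim's induction \cite{Op}.

Let $(X_1,\dots,X_n)$ have law proportional to $\prod_{i<j}|x_i-x_j|\prod_i\nu(dx_i)$, where $\nu$ has an almost everywhere positive density with Gaussian decay. We claim that $\operatorname{Cov}(\phi(X_1),\phi(X_2))\le0$ for every bounded $\phi$.

For $n=2$, the form $\mathcal Q(\phi,\phi)=\iint|x-y|\phi(x)\phi(y)\,d\nu\,d\nu$ is nonpositive on the hyperplane $\int\phi\,d\nu=0$. So it has only one positive direction. This implies $\mathcal Q(\phi,\phi)\mathcal Q(1,1)\le\mathcal Q(\phi,1)^2$, which is the claim.

For $n>2$, let $P\phi(X_n)=\E[\phi(X_1)\mid X_n]$. This is a self-adjoint contraction on the centered functions in $L^2$ of the marginal law. Given $X_n$, the other points have a law of the same form. By induction and the law of total covariance, $P\le P^2$. So the spectrum of $P$ misses $(0,1)$. If it contained $1$, then $1$ would be an eigenvalue, and an eigenfunction would satisfy $\phi(X_1)=\phi(X_2)$ almost surely, which is impossible. Hence $P\le0$, proving the claim.

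Now put $\varphi=e^\phi-1$ and $F(t)=\log\E\prod_i(1+t\varphi(X_i))$ for $0\le t\le1$, where the $X_i$ are the unordered GOE eigenvalues. Let $\phi_t=\varphi/(1+t\varphi)$. Under the law tilted by the product, which again has the above form,
$$F''(t)=\sum_{i\ne j}\operatorname{Cov}_t(\phi_t(X_i),\phi_t(X_j))-\sum_i(\E_t\phi_t(X_i))^2\le0 .$$
Thus $F(1)\le F'(0)=\int(e^\phi-1)\rho_n$.

\subsection{The Density}
By rigidity, both $\rho_n$ and $n\rho$ give mass at most $n^{C\eps}$ to the set $|y|>2-n^{-2/3+\eps}$. We work on its complement. There the GUE one-point density differs from $n\rho$ by $O(1/(4-y^2))$, by \cite{GT}. This has integral $O(\log n)$.

Let $\varphi_j$ be the normalized Hermite functions, and put $A_j=\int_0^\infty\varphi_j$ and $B_j=\int_\R\varphi_j$. In the variable $x=y\sqrt{n/2}$, the GOE density exceeds the GUE density by $\sqrt{n/2}\,\varphi_{n-1}\Phi$, where \cite[Chapter 7]{M}
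$$\Phi(x)=\frac12\int\operatorname{sgn}(x-t)\varphi_n(t)dt+\one_{n\text{ odd}}\frac{\sqrt{2/n}}{B_{n-1}} .$$
Put $q=2n+1-x^2$. In our region, $|\varphi_n|+|\varphi_{n-1}|\le Cq^{-1/4}$ \cite{AW}. Since $\varphi_n''=-q\varphi_n$, interpolation gives $|\varphi_n'|\le Cq^{1/4}$. Integrating $\Phi'=-\varphi_n''/q$ by parts gives $|\Phi(x)-\Phi(0)|\le Cq^{-3/4}$.

For even $n$ we have $\Phi(0)=0$. For odd $n$, integrate the recurrence $\varphi_j'=\sqrt{j/2}\,\varphi_{j-1}-\sqrt{(j+1)/2}\,\varphi_{j+1}$ over $(0,\infty)$ for even $j$, and over $\R$ for odd $j$. This gives
$$\sqrt{n/2}\,A_nB_{n-1}=\sum_{2l<n}\varphi_{2l}(0)B_{2l}=\sqrt2\sum_{2l<n}\binom{2l}l\Big(-\frac14\Big)^l=1+O(n^{-1/2}).$$
As $B_{n-1}\asymp n^{-1/4}$, we obtain $\Phi(0)=\sqrt{2/n}/B_{n-1}-A_n=O(n^{-3/4})$.

In both cases the two densities differ by $O(\sqrt n/q)$, which has integral $O(\log n)$ over our region. \qed

\end{document}
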